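# Turing Kernel Bounds for Path Packing Problems

Claude

*Autonomous unpublished manuscript*

**Abstract**

Jansen and Marx classified the hereditary pattern classes for which subgraph testing and packing have polynomial Turing kernels. For classes containing all paths, their negative answer was an assumption. We study this remaining case. We show that finding disjoint paths of prescribed lengths, with $k$ vertices in total, has a Turing kernel of size $k^{\mathcal O(\log\log k/\log\log\log k)}$. The exponent in the underlying marking theorem is optimal. A matching reduction excludes polynomial Turing kernels unless $\kappa$-Clique can be decided in polynomial time with queries of size $\kappa^{\mathcal O(1)}n^{o(1)}$. This removes the assumption about paths from both classifications.

## 1 Introduction

A Turing kernel solves a parameterized problem in polynomial time with the help of an oracle for small instances. The main evidence against polynomial Turing kernels is hardness for the class WK[1] of Hermelin et al. [7]. Their conjecture says that a $\kappa$-clique in an $n$-vertex graph cannot be detected in polynomial time with queries of size $(\kappa\log n)^{\mathcal O(1)}$.

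Jansen and Marx [9] asked for which hereditary classes $\mathcal F$ one can find, or pack, patterns from $\mathcal F$ by a polynomial Turing kernel. They gave kernels for some classes, and W[1]- or WK[1]-hardness for all other classes that exclude a path. For classes containing all paths they assumed that Long Path has no polynomial Turing kernel. This assumption has not been connected to WK[1], and it fails on broad classes of host graphs [8, 10].

A hereditary class containing all paths also contains their disjoint unions. The question that decides the missing case is therefore whether Path Packing, which asks for $q$ disjoint paths on $\ell$ vertices, has a polynomial Turing kernel in $k=q\ell$. Let $\varphi(x)$ be the least integer $J\ge2$ with $J^J\ge\log x$, so that $\varphi(x)=\Theta(\log\log x/\log\log\log x)$. We prove the following.

1. Path Packing has a Turing kernel of size $k^{\mathcal O(\varphi(k))}$ on all graphs, even if the paths have different prescribed lengths. Hence it is not WK[1]-hard unless all of WK[1] has Turing kernels of this size.

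2. The kernel rests on a marking theorem: in a graph without a $k$-vertex path, $k^{\mathcal O(\varphi(k))}$ vertices suffice to realize all linkages between $\mathcal O(k)$ terminals. We show unconditionally that $k^{\Omega(\varphi(k))}$ vertices can be necessary.

3. Path Packing has a polynomial Turing kernel *if and only if* Clique can be decided in polynomial time with queries of size $\kappa^{\mathcal O(1)}n^{\mathcal O(1/\varphi(n))}$.

4. Both dichotomies of Jansen and Marx hold if FPT $\ne$ W[1] and Clique cannot be decided in polynomial time with queries of size $\kappa^{\mathcal O(1)}n^{o(1)}$.

The hypothesis on Clique is formally stronger than the WK[1] conjecture, and we do not obtain the lower bound from that conjecture alone. By the third result, any lower bound for Path Packing must entail a strengthening of this kind.

**Related work.** Our starting point is the marking argument of Bodlaender, Jansen and Kratsch [1]. For each pair of vertices in a modulator, they keep the few components that connect the pair best. A solution visits few components, so it can be rerouted through a kept one that it has not used. Applying this on $\Theta(\log k)$ nested levels would keep $k^{\Theta(\log k)}$ vertices. We obtain the right bound by letting one pair choose among the regions many levels below it.

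Jansen [8] introduced the scheme of decomposing, querying and reducing, and used Tutte decompositions [11] to give Turing kernels for Long Path on planar and other graphs. Jansen, Pilipczuk and Wrochna [10] extended this to graphs excluding a topological minor. Our treatment of regions crossed a constant number of times is theirs. A recent preprint [12] reduces $\kappa$-Clique to finding a *directed* path on $\mathcal O(\kappa^2\log n)$ vertices. By our first result, a reduction that efficient is unlikely to exist for Path Packing.

**Organization.** Section 2 fixes notation and states the hypothesis. Section 3 decomposes graphs without long paths. Section 4 derives the marking theorem and the Turing kernel, and Section 5 proves the matching lower bounds. Section 6 gives the dichotomies, and Section 7 lists open questions.

## 2 Preliminaries

**Graphs.** Graphs are simple and undirected, and logarithms have base two. A vertex set is *connected* if it is nonempty and induces a connected subgraph. We write $N(A)$ for the neighbors of $A$ outside $A$. Let $\lambda(F)$ be the number of vertices on a longest path of $F$. Let $\operatorname{circ}(F)$ be the length of a longest cycle, or $2$ if $F$ is a forest. The first of the following facts is immediate from Menger's theorem, and the second is due to Bondy and Locke [2].

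**Proposition 1.** *(a) If a 2-connected graph has a cycle of length $\theta$, then any two of its vertices are joined by a path with at least $\theta/2$ edges. (b) A path in a 3-connected graph $H$ has at most $\frac52\operatorname{circ}(H)$ edges.*

**Turing kernelization.** A *Turing kernel of size $f$* decides an instance with parameter $k$ in polynomial time, using oracle queries of size at most $f(k)$ to the same problem. For an NP-complete problem we may query any language in NP, since a Karp reduction translates the queries back with polynomial blow-up. All oracles below are in NP.

An instance of Clique is an $n$-vertex graph and a target size $\kappa$. With parameter $\kappa\log n$ this problem is WK[1]-complete [7]. Thus the following statement implies that WK[1]-hard problems in NP have no polynomial Turing kernels.

**Hypothesis 1.** Clique cannot be decided in polynomial time with queries of size $\kappa^{\mathcal O(1)}n^{o(1)}$.

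Its analogue for many-one reductions holds unless NP $\subseteq$ coNP/poly, by taking disjoint unions and applying [3, 6].

**Problems considered in this work.** Our upper bound is for the following problem.

> **Linear Forest**
> **Input:** A graph $G$ and positive integers $\ell_1,\dots,\ell_q$.
> **Parameter:** $k:=\ell_1+\dots+\ell_q$.
> **Question:** Does $G$ contain vertex-disjoint paths on $\ell_1,\dots,\ell_q$ vertices?

Our lower bound is for Path Packing, the special case $\ell_1=\dots=\ell_q$. Both problems are NP-complete. We assume $2\le k\le|V(G)|$.

## 3 A decomposition of graphs without long paths

The following theorem provides nested regions whose boundaries grow slowly.

**Theorem 1.** *Let $G$ have no path on $k$ vertices. There is a rooted tree whose nodes $t$ carry sets $Y_t\subseteq R_t\subseteq V(G)$. The* region *$R_t$ of the root is $V(G)$, and every other region is contained in that of its parent. The children of each node $t$ are partitioned into* groups*, each with an integer* cost *$r\ge1$ and a set $X\subseteq R_t$, such that:*

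- **(D1)** *The node $t$ has at most $2^r$ groups of cost $r$.*
- **(D2)** *The regions in a group are disjoint from each other and from $X$. Every path in $G[R_t]$ meets at most $2^r$ of them.*
- **(D3)** *We have $|X|+2\le2^r$. Each region in the group has at most two neighbors in $R_t\setminus X$, called its* gates.
- **(D4)** *The costs along any path from the root sum to $\mathcal O(\log k)$.*
- **(D5)** *Each $Y_t$ has size $k^{\mathcal O(1)}$. For every connected set $A$ there is a node $t$ with $A\subseteq R_t$ and $A\cap Y_t\ne\emptyset$.*

*The tree can be computed in polynomial time, given a subroutine that finds longest cycles in minors of $G$.*

The construction alternates between splitting along separators of size two and removing a longest cycle.

### 3.1 Separators of size two

Call $W\subseteq V(F)$ a *frame* of $F$ if every component of $F-W$ has at most two neighbors. The *torso* $F\langle W\rangle$ is the graph on $W$ in which two vertices are adjacent if $F$ joins them by a path with no interior vertex in $W$.

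**Observation 1.** Let $W$ be a frame of $F$.

1. Paths and cycles of $F\langle W\rangle$ *lift* to paths and cycles of $F$ that are at least as long. A path or connected set of $F$ that meets $W$ restricts to a path or connected set of $F\langle W\rangle$.
2. For any $X$, the set $W\setminus X$ is a frame of $F-X$. If $X\subseteq W$, its torso is $F\langle W\rangle-X$.
3. A set $W'\subseteq W$ is a frame of $F$ if and only if it is a frame of $F\langle W\rangle$, and the two torsos agree.

Lifting works because each component of $F-W$ realizes at most one torso edge. For (3), the components of $F\langle W\rangle-W'$ are the nonempty intersections of $W$ with components of $F-W'$, and they have the same neighbors.

We need a rooted form of Tutte's decomposition with a quantitative addition.

**Lemma 1.** *Given a frame $M$ of $F$, one can compute in polynomial time a collection of* parts *$(\Omega,S)$, where $\Omega\subseteq V(F)\setminus M$ is connected, $|N(\Omega)|\le2$, and $S$ is a nonempty frame of $F[\Omega]$, such that:*

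1. *The sets $S$ partition $V(F)\setminus M$. For each connected $A\subseteq V(F)\setminus M$, some part has $A\subseteq\Omega$ and $A\cap S\ne\emptyset$.*
2. *If $M=\emptyset$ and $|S|>1$, then $F[\Omega]\langle S\rangle$ arises by deleting two vertices from a 3-connected minor $H$ of $F$.*
3. *Let $\theta\ge2$ be a power of two and $\beta=(6\lambda(F)/\theta)^2$. The parts with $\operatorname{circ}(F[\Omega]\langle S\rangle)\ge\theta$ can be divided into at most $\beta$ families. Within a family the sets $\Omega$ are disjoint and nonadjacent, and each path of $F$ meets at most $\beta$ of them.*

*Proof.* Start with the components $\Omega$ of $F-M$. For each we choose $S$ as below and recurse on the components of $F[\Omega\setminus S]$, its *children*. This gives (1). Since $\Omega$ is connected, each child has a neighbor in $S$.

If $|N(\Omega)|\le1$, let $S$ be a single vertex of $\Omega$, adjacent to $N(\Omega)$ if that set is nonempty.

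If $N(\Omega)=\{x,y\}$, start with $S=\Omega$. Let $H$ be the torso of $F[\Omega\cup\{x,y\}]$ on $S\cup\{x,y\}$, with the edge $xy$ added. While a set of at most two vertices disconnects $H$, remove from $S$ a resulting component that avoids $x$ and $y$, and update $H$. By Observation 1(3), every component of $F[\Omega\setminus S]$ keeps at most two neighbors. The set $S$ stays nonempty because both $x$ and $y$ have an $H$-neighbor in it. In the end $H$ is a triangle or 3-connected, and $H-\{x,y\}=F[\Omega]\langle S\rangle$.

For (2) it suffices to show that $F-\Omega$ has an $x$–$y$ path whenever $N(\Omega)=\{x,y\}$. If the parent of $\Omega$ has at most one neighbor, then $xy$ is an edge of $F$. Otherwise $xy$ lies on a cycle of the parent's graph $H$. By induction the rest of this cycle lifts to a path avoiding $\Omega$.

For (3), call the parts in question *heavy* and write $\lambda=\lambda(F)$. Divide them by their number of heavy ancestors. Sets in one family are then disjoint and nonadjacent.

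*Case $\theta=2$.* A path meets at most $\lambda$ disjoint sets. Consider a chain $\Omega_1\supset\dots\supset\Omega_m$ of successive children. A path inside $\Omega_1$ from $S_1$ to $\Omega_m$ meets $N(\Omega_i)$ for all $i\ge2$. So some vertex $x$ lies in at least $(m-1)/\lambda$ of these neighborhoods. Let $a$ and $b$ be the first and last such indices. For $a<i\le b$, the set $N(\Omega_i)$ consists of $x$ and a vertex of $S_{i-1}$. A path inside $\Omega_a$ from $S_a$ to $\Omega_b$ avoids $x$, so it meets $S_a,\dots,S_{b-1}$ and $\Omega_b$. Hence $b-a+1\le\lambda$ and $m\le\lambda^2+1\le\beta$.

*Case $\theta\ge4$.* We may assume $\theta\le\lambda$. Every heavy part has two neighbors $x,y$ and a 3-connected graph $H$. Suppose a path meets $m$ members of a family. It crosses all but two of them from $x$ to $y$. Applying Proposition 1(a) to $H-xy$, we can replace each crossing by one with at least $\theta/2$ edges. Thus $m\le2\lambda/\theta+2\le\beta$.

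To count the families, let $f(\Omega)$ be the largest number such that every $x\in N(\Omega)$ starts a path with $f(\Omega)$ edges whose other vertices lie in $\Omega$. We only use this when $N(\Omega)\ne\emptyset$. For a child $\Omega'$ we have $f(\Omega)\ge f(\Omega')$, by first walking to $N(\Omega')$.

Now let $\Omega$ be heavy with $N(\Omega)=\{x,y\}$, and take $x'\in N(\Omega')\cap S$. The 2-connected graph $H-y$ has an $x$–$x'$ path with at least $\theta/2$ edges. If it uses an edge between two vertices of $N(\Omega')$, then that edge is its last, and we drop it. The remaining path ends in $N(\Omega')$ and lifts without entering $\Omega'$. So $f(\Omega)\ge f(\Omega')+\theta/2-1\ge f(\Omega')+\theta/4$. There are therefore at most $4\lambda/\theta+1\le\beta$ families. □

### 3.2 Cycles beside a longest cycle

**Lemma 2.** *Let $C$ be a longest cycle of a 3-connected graph $H$, and let $c$ be its length.*

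1. *Every cycle disjoint from $C$ has length at most $c/2$.*
2. *For $0<\theta\le c$ there is a set $Z$ of at most $(5c/\theta)^4$ vertices such that no cycle of length at least $\theta$ in $H-V(C)-Z$ has three disjoint paths to $C$ in $H-Z$.*

*Proof.* (1) Join such a cycle $C'$ to $C$ by three disjoint paths. For each two of the paths, form a cycle using the arcs of $C$ and $C'$ that contain the ends of the third. The three lengths sum to at least $2c+2|C'|$ and to at most $3c$.

(2) Start with $Z=\emptyset$ and call a cycle *bad* if it violates the statement. While a bad cycle exists, root the block forest of $H-V(C)-Z$. Choose a block $Q$ that contains a bad cycle while none of its descendants does. Let $U$ be the union of $Q$ and its descendants, and let $x$ be the cut vertex above $Q$, if there is one.

Two of the cycle's three paths avoid $x$. With the longer arc between them they form an *ear*: a path with at least $\theta/2$ edges, both ends on $C$, and interior in $U$. Add to $Z$ the vertex $x$, the ends of the ear, and a minimum set separating $Q$ from $C$ in $H$.

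This separator has at most $2c/\theta$ vertices. Otherwise Menger's theorem gives two disjoint $Q$–$C$ paths whose ends are at distance less than $\theta/2$ along $C$. Proposition 1(a), applied to $Q$, would then lengthen $C$.

Any later bad cycle, together with its three paths minus their last vertices, is connected and avoids $x$. It therefore lies inside $U$ or avoids $U$. It cannot lie inside, because $Q$ is now separated from $C$ and the descendants of $Q$ had no bad cycle. Hence the ears are pairwise disjoint.

Suppose we obtain $m$ ears. View $C$ minus an edge as a line, and each ear as the interval between its ends. Either $m^{1/3}$ intervals are pairwise disjoint, or $m^{2/3}$ share a point. In the first case a path along the line can take those ears as detours. In the second case, by the Erdős–Szekeres theorem [4], there are $m^{1/3}$ of them whose right ends are monotone in the order of their left ends. A path can traverse these in alternating directions, following the line between consecutive ears.

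Proposition 1(b) now gives $m^{1/3}\theta/2\le5c/2$. Thus $|Z|\le(5c/\theta)^3(3+2c/\theta)\le(5c/\theta)^4$. □

To compute $Z$ with only a longest-cycle subroutine, call a *block* bad if it has a cycle of length at least $\theta$ and three disjoint paths to $C$ in $H-Z$. Choose a deepest bad block as $Q$. Proposition 1(a) supplies the ear, and the argument is otherwise unchanged.

### 3.3 Building the tree

*Proof of Theorem 1.* Each node has a region $R$, a nonempty frame $S$ of $G[R]$, and the torso $F=G[R]\langle S\rangle$. At the root, $R=S=V(G)$.

**Creating children.** Let $X\subseteq S$, and let $M\subseteq W$ be frames of $F-X$. The operation $\operatorname{branch}(X,W,M)$ applies Lemma 1 to $M$ and
$$F^\circ=(F-X)\langle W\rangle=G[R\setminus X]\langle W\rangle .$$
Each part $(\Omega,S')$ yields a child with frame $S'$. Its region $R'$ consists of $\Omega$ and all components of $G[R\setminus X]-W$ with a neighbor in $\Omega$. By Observation 1, its torso is $F^\circ[\Omega]\langle S'\rangle$. Its neighbors in $R\setminus X$ lie in $N_{F^\circ}(\Omega)$, so there are at most two.

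For each power of two $\theta$, group the children whose torsos have circumference in $[\theta,2\theta)$ by the families of Lemma 1(3). Regions in a group are disjoint because their sets $\Omega$ are disjoint and nonadjacent. A path in $G[R\setminus X]$ that meets $R'$ but not $\Omega$ has an end in $R'$. Consequently a path in $G[R]$ meets at most
$$(|X|+1)\big((6\lambda(F)/\theta)^2+2\big)\tag{1}$$
regions of the group. Moreover, a connected set $A\subseteq R\setminus X$ that meets $W$ and avoids $M$ lies in the region of some child and meets its frame.

**Even depth.** Put $Y_t=\emptyset$ and apply $\operatorname{branch}(\emptyset,S,\emptyset)$.

**Odd depth.** If $|S|=1$, the node is a leaf and $Y_t=S$. Otherwise $F$ is a 3-connected graph $H$ minus two vertices, by Lemma 1(2). Let $C$ be a longest cycle of $H$, of length $c\ge4$, and put $z=\lceil\log c\rceil$. For $1\le j<z$, let $Z_j$ be given by Lemma 2 for the threshold $c/2^j$. Define
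$$X_j=S\cap(Z_1\cup\dots\cup Z_j)\quad(j<z),\qquad Y_t=X_z=X_{z-1}\cup(S\cap V(C)).$$

Put $M_0=S$ and $M_z=\emptyset$. For $1\le j<z$, start with the frame $M=M_{j-1}\setminus X_j$ of $F-X_j$. While there are a set $T$ of at most two vertices and a component $K$ of $F-X_j-T$ that meets $M$ and avoids $C$, replace $M$ by $M\setminus K$. Call the result $M_j$. It contains $(S\cap V(C))\setminus X_j$.

Each replacement leaves a frame. Indeed, a torso neighbor of $M\cap K$ either lies in $T$ or is reached through a component of $F-X_j-M$ that meets $T$. Each such component accounts for at most one neighbor. So there are at most two, and Observation 1(3) applies.

Now apply $\operatorname{branch}(X_j,M_{j-1}\setminus X_j,M_j)$ for $j=1,\dots,z$. We claim that if a child created at stage $j$ has a torso of circumference $\sigma$, then
$$\sigma\le c/2\qquad\text{and}\qquad2^j\le4c/\sigma.\tag{2}$$
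This is clear for $\sigma=2$. Otherwise a longest cycle of the torso lifts to a cycle $C'$ in $F-X_j-M_j$. It avoids $C$ and has at least three vertices in $M_{j-1}$. Lemma 2(1) gives the first inequality, and hence the second for $j=1$. For $j\ge2$, the stopping condition for $M_{j-1}$ shows that no two vertices separate $C'$ from $C$ in $F-X_{j-1}$. Menger's theorem and the choice of $Z_{j-1}$ give $\sigma<c/2^{j-1}$.

**Costs.** Along a path from the root, let $\sigma_i$ be the circumference of the torso at depth $i$, and put $\sigma_{-2}=\sigma_{-1}=k$. This sequence is nonincreasing. At an inner node of odd depth $i$ we have $c\le\sigma_{i-1}$, so (2) gives $\sigma_{i+1}\le\sigma_{i-1}/2$. The depth is therefore $\mathcal O(\log k)$. Also, $\lambda(F)$ never increases along the path. With Proposition 1(b) this gives $\lambda(F)\le3\sigma_{i-2}$ at every inner node of depth $i$.

For groups with threshold $\theta$ below a node of depth $i$, put $\rho=2\sigma_{i-2}/\theta\ge2$. Then $\lambda(F)/\theta=\mathcal O(\rho)$. By (2), only stages with $2^j\le2\rho$ contribute, and these have $|X_j|=\mathcal O(\rho^4)$. So the number of these groups, the quantity (1), and $|X|+2$ are all at most $\rho^\gamma$ for an absolute constant $\gamma\ge1$.

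Give the groups cost $\lceil\gamma\log\rho\rceil$. Different thresholds receive different costs, so (D1)–(D3) hold. The cost of the step to depth $i+1$ is $\mathcal O(1+\log(\sigma_{i-2}/\sigma_{i+1}))$. These terms telescope, which proves (D4).

For (D5), note that $|X_z|=\mathcal O(c^4)$. Suppose a connected set $A\subseteq R_t$ meets the frame of $t$ and avoids $Y_t$. Then it lies in the region of a child and meets its frame. At odd depth we use the first stage $j$ with $A\cap M_j=\emptyset$. Descending from the root, we reach the required node.

Finally, frames at the same depth are disjoint, so the tree has $\mathcal O(|V(G)|\log k)$ nodes. □

## 4 Turing kernels for path packing problems

In Sections 4.1 and 4.2, the vertices of $G$ are partitioned into sets $D$ and $B$, where $|B|\le3k$ and $G[D]$ has no path on $k$ vertices.

A *linkage* is a set of paths with ends in $B$ and with nonempty, pairwise disjoint interiors in $D$, such that each vertex of $B$ is an end of at most two paths. It contains at most $\mu:=3k^2$ vertices of $D$. A linkage *dominates* another if their paths correspond bijectively, with the same ends, and each path of the first is at least as long as its counterpart.

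A *short query* is an instance of Clique with $\kappa=\mathcal O(k)$ and $(|V(G)|+k)^{\mathcal O(1)}$ vertices. It can express any system of binary constraints on $\mathcal O(k)$ variables that range over vertices. In particular, short queries find the longest cycles needed in Theorem 1.

**Theorem 2.** *There is a set $Z\subseteq D$ of size $k^{\mathcal O(\varphi(k))}$ such that every linkage is dominated by a linkage in $G[Z\cup B]$. It can be computed with short queries in time polynomial in $|V(G)|+k^{\varphi(k)}$.*

### 4.1 Optimal linkages

Give the $i$th vertex of $D$ weight $1+2^{-i}$. Distinct subsets of $D$ have distinct weights, and a heavier set is never smaller. A linkage is *optimal* if no linkage dominating it is heavier. Every linkage is dominated by an optimal one.

Let $L$ be a linkage and $R\subseteq D$. We call $R$ *used* if it meets $L$. An *$R$-segment* is a subpath of $L$ with nonempty interior in $R$ and both ends outside $R$. Each vertex is an end of at most two $R$-segments. For $a,b\notin R$, let $\operatorname{val}(R;a,b)$ be the largest weight of the interior of an $a$–$b$ path with nonempty interior in $R$, or $0$ if there is none.

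The first part of the next lemma is the exchange argument of [1]. The second follows [10].

**Lemma 3.**

1. *If an optimal linkage has an $R$-segment with ends $a,b$, then every $R'\subseteq D\setminus\{a,b\}$ with $\operatorname{val}(R';a,b)\ge\operatorname{val}(R;a,b)$ is used.*
2. *For each $R\subseteq D$ there is a set $Z(R)$ of size $(|N(R)|+k)^{\mathcal O(1)}$ that contains $V(L)\cap R$ for every optimal linkage $L$ with at most four $R$-segments.*

*Both $\operatorname{val}$ and $Z(R)$ can be computed in polynomial time with short queries.*

*Proof.* (1) If $R'$ were unused, replacing the segment by the best path through $R'$ would give a heavier dominating linkage.

(2) Consider every list of at most four pairs of ends from $N(R)$, each with a prescribed interior size below $k$. If the list can be realized by paths with disjoint interiors in $R$, put the heaviest possible union of these interiors into $Z(R)$. By optimality, $V(L)\cap R$ is one of these unions.

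To find the heaviest union, go through the vertices in order, and require each one if a realization containing all required vertices still exists. This test is a short query. It has a variable for each position on the paths, and a variable giving the position of each of the $\mathcal O(k)$ required vertices. □

### 4.2 Regions with many segments

Apply Theorem 1 to $G[D]$. A node $t$ is *busy* if some optimal linkage has at least five segments in every region on the path from the root to $t$, both included.

**Lemma 4.** *Within the resources of Theorem 2, one can compute a set $\mathcal N$ of $k^{\mathcal O(\varphi(k))}$ nodes that contains all busy nodes.*

*Proof.* Put $J=\varphi(k)$. We describe each busy node by $\mathcal O(J\log k)$ bits, from which it can be recovered using only the tree and $\operatorname{val}$. Decoding all strings of this length produces $\mathcal N$.

Fix a busy node, a linkage $L$ witnessing this, and the path $t_0,\dots,t_h$ from the root to the node. Write $R_i=R_{t_i}$. For $i\ge1$, let $r_i$ and $X_i$ be the cost and set of the group of $t_i$. Let $B_i$ consist of $X_i$ and the gates of $R_i$, so that $B_i\subseteq R_{i-1}\setminus R_i$. Put $B_0=B$ and $r_0=\lceil\log3k\rceil$. Then
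$$|B_i|\le2^{r_i},\qquad N(R_e)\subseteq B_0\cup\dots\cup B_e,\qquad T:=r_0+\dots+r_h=\mathcal O(\log k).$$

Let $p_e$ be the number of $R_e$-segments, so $5\le p_e\le\mu$. For $s\le e$ put $\Delta(s,e)=r_{s+1}+\dots+r_e$. The region $R_e$ has at most $2^{\Delta(s,e)}$ neighbors in $R_s$. Hence
$$\text{all but at most }2^{\Delta(s,e)+1}\text{ of the }R_e\text{-segments are }R_s\text{-segments.}\tag{3}$$

Define the *price* of a vertex set $W$ as $\sum_i r_i|W\cap B_i|$. Up to a constant factor and $\mathcal O(h)$ further bits, this is the cost of listing $W$ by positions in the sets $B_i$.

**Claim 1.** *For each integer $P\ge1$ there are $P$* tracks*, each designating an $R_e$-segment at every level $e$ with $p_e\ge P$, with the following properties. Different tracks designate different segments at each level. The set of ends of a track's segments has price at most $4T$ on average over the tracks.*

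*Proof.* A *strand* is a directed edge $(u,u')$ of $L$ such that $u\notin R_e$ and $u'\in R_e$ for some $e$. It is *alive* at these levels $e$. They form an interval that begins at its *birth*, the level $i$ with $u\in B_i$. Order the strands by birth. Among those of equal birth, put longer-lived strands first, breaking remaining ties arbitrarily.

The end edges of an $R_e$-segment are two strands. We say that the earlier one *owns* the segment. When $e$ increases and a strand stays alive, its partner either stays the same or is replaced by a newborn strand. So the levels at which a strand is an owner form an interval. This interval contains the birth of every partner that the strand has as an owner.

Select the first $2P$ strands of each birth level, or all of them if there are fewer. Suppose $p_e\ge P$, and consider the first $2P$ strands alive at $e$. All are selected. At least $P$ are owners, since the partner of a non-owner precedes it. Thus the ownership intervals of selected strands cover each such level at least $P$ times.

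These intervals contain $P$ disjoint covers, by the usual sweep. Keep one current interval for each cover, and replace it by an unassigned interval when it fails to contain the next level to be covered. Then make each cover inclusion-minimal, so that no level lies in three of its intervals. A cover defines a track by designating, at each level, a segment owned by one of its strands.

In each $B_i$, one track has at most two non-owner ends, and all tracks together have at most $2P$ owner ends. The price bound follows. ◇

A *jump* $(s,e)$, where $s<e$, is *supported* by $W$ if some $R_e$-segment has both ends in $W\cap(B_0\cup\dots\cup B_s\cup X_{s+1})$.

**Claim 2.** *There are a set $W$ of price $\mathcal O(JT)$ and a sequence of jumps from $0$ to $h$, all supported by $W$, such that $\sum_{(s,e)}\log p_s=\mathcal O(JT)$.*

*Proof.* Put into $W$ the ends of all five tracks for $P=5$, at price at most $20T$. At most four $R_e$-segments end in a gate of $R_e$. Hence every single step $(e-1,e)$ is supported.

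Let $P_j=4^{J^j}$. For each $j\ge1$ with $P_j\le\mu$, choose one of the $P_j$ tracks uniformly at random and add its ends to $W$. Since $J^J\ge\log k$, there are at most $J+1$ such indices. The expected price of $W$ is $\mathcal O(JT)$.

Divide the levels into blocks, working backwards from $e=h$. Given $e>0$, let $j\ge0$ be least with $p_e<P_{j+1}$. Let $s<e$ be largest with $\Delta(s,e)\ge J^j$, or let $s=0$ if there is no such level. This defines a block $(s,e]$ of *class* $j$, and we continue from $s$. Note that $\Delta(s+1,e)<J^j$, so the block has at most $J^j$ steps.

By (3), every level $i\in[s,e]$ has $\log p_i\le\omega$, where $\omega:=\log p_s+\Delta(s,e)+1$. We claim that the values $\omega$ sum to $\mathcal O(JT)$ over all blocks. For the two blocks nearest the root, use $\log p_s\le\log\mu$. Any other block is preceded by a block $(s',s]$ of some class $j'$ with $s'>0$. Then $\log p_s<2J^{j'+1}\le2J\Delta(s',s)$, and the claim follows.

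A block of class $0$ is a single step. For a block of class $j\ge1$ we have $p_e\ge P_j$, so the chosen track designates an $R_e$-segment. If this is also an $R_{s+1}$-segment, cross the block by $(s,s+1)$ followed, if $s+1<e$, by $(s+1,e)$. Otherwise use single steps. By (3), the latter happens with probability at most $2^{J^j}/P_j=2^{-J^j}$.

The expected number of jumps in a block is therefore at most three. So the price of $W$ plus $\sum\log p_s$ has expectation $\mathcal O(JT)$, and some outcome attains this bound. ◇

Fix a supporting segment for each jump, and remove from $W$ all vertices that are not ends of these segments. The description of $t_h$ uses self-delimiting codes. It begins with:

- the *label* of each group on the path, meaning its cost and its index among the groups of that cost;
- the levels at which jumps end;
- the vertices of $W$, as positions in $B$, in the sets $X_i$, or among the gates.

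By (D1) and Claim 2 this takes $\mathcal O(JT)$ bits.

Suppose the decoder has found $t_s$ and the next jump is $(s,e)$. It then knows $B_0,\dots,B_s$ and $X_{s+1}$. It maintains a pool of those vertices of $W$ in these sets that support this or a later jump. One extra bit at each use tells it when a vertex leaves the pool. A pool vertex outside $X_{s+1}$ is an end of an $R_s$-segment, so the pool has size at most $2p_s+2^{r_{s+1}}$. We specify the ends $a,b$ of the supporting segment by their positions in the pool.

The *candidates* are the descendants of $t_s$ reached by the same labels as $t_e$. The decoder sorts them by decreasing $\operatorname{val}(\cdot\,;a,b)$, breaking ties in a fixed way. We specify the rank of $t_e$ in this order. By Lemma 3(1), the rank is at most the number of candidates whose regions are used.

To bound that number, note that $L$ meets $R_s$ in $p_s$ paths. By (D2) and (D3), a path in a region meets at most $2^r$ children in a group of cost $r$, each in at most $2^r+1$ subpaths. Since $2^r(2^r+1)\le8^r$, at most $p_s8^{\Delta(s,e)}$ candidates are used.

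Each jump thus needs $\mathcal O(\log p_s+\Delta(s,e))$ bits. By Claim 2 the total is $\mathcal O(JT)$. □

*Proof of Theorem 2.* Let $Y=\bigcup_{t\in\mathcal N}Y_t$. For each pair $a,b\in Y\cup B$, select the $\mu$ components $A$ of $G[D\setminus Y]$ with largest $\operatorname{val}(A;a,b)$, or all components if there are fewer. For each selected $A$, take a node $t$ as in (D5), and mark $Z(R)$ for every region $R$ on the path from the root to $t$. Let $Z$ consist of $Y$ and the marked vertices. Every region has $k^{\mathcal O(1)}$ neighbors by (D3) and (D4), so $|Z|=k^{\mathcal O(\varphi(k))}$.

Let $L$ be optimal, and let $v\in D\setminus Y$ be a vertex of $L$, lying in the component $A$. Some $A$-segment has ends $a,b\in Y\cup B$. At most $\mu$ components are used, so Lemma 3(1) shows that $A$ was selected. Its node $t$ is not in $\mathcal N$, because $A$ meets $Y_t$ and avoids $Y$. Hence $t$ is not busy, and $L$ has at most four segments in some region $R\supseteq A$ on the path to $t$. By Lemma 3(2), $v$ is marked. Thus every optimal linkage lies in $G[Z\cup B]$. □

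### 4.3 The reduction rule

Now let $G$ be the graph of a Linear Forest instance. Let $N=k^{\gamma\varphi(k)}$ bound $|Z|$ in Theorem 2, for a suitable integer constant $\gamma\ge1$. A path on $k$ vertices can be cut into a solution.

**Reduction Rule 1.** Suppose $|V(G)|>N$. Compute a depth-first search forest, and answer YES if a path from a root has $k$ vertices. Otherwise add a virtual common root and take a deepest node with more than $N$ proper descendants. Unite subtrees of its children until the union $D$ has more than $N$ vertices. Answer YES if $G[D]$ has a path on $k$ vertices. Otherwise let $B$ consist of $N(D)$ and $2q$ temporary vertices adjacent to all of $V(G)$. Apply Theorem 2 to the graph on $D\cup B$, and delete $D\setminus Z$ from $G$.

**Theorem 3.** *Linear Forest can be decided in polynomial time by queries to Clique with $\kappa=\mathcal O(k)$ and $n=k^{\mathcal O(\varphi(k))}$. In particular, Linear Forest and Path Packing have Turing kernels of size $k^{\mathcal O(\varphi(k))}$.*

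*Proof.* In Rule 1 we have $N<|D|\le2N+1$. The set $N(D)$ lies on one path from a root, so $|B|\le3k$. All queries have the stated size. The rule runs in polynomial time because it is only applied when $|V(G)|>N$. If it does not answer, it deletes a vertex.

To see that the deletion is safe, extend each path of a solution by two private temporary vertices as its ends. The $D$-segments of the extended paths form a linkage. Replace it by a dominating linkage within $Z\cup B$, remove the temporary vertices, and shorten the paths as needed.

Once at most $N$ vertices remain, one more short query decides the instance. □

Composing this kernel with a reduction gives the following.

**Corollary 1.** *If Path Packing is WK[1]-hard, then every problem in WK[1] can be decided in polynomial time with queries of size $k^{\mathcal O(\varphi(k))}$, where $k$ is its parameter.*

## 5 Lower bounds for path packing problems

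We first build a graph without long paths in which disjoint paths look up an entry of a large table. We then combine such graphs into a reduction from Clique.

### 5.1 A lookup gadget

Fix $J\ge2$ and a positive multiple $b$ of $J^{2J}$. An *address* is a word $a=a_1\cdots a_J$ with $a_j\in\{0,1\}^b$. We read its $j$th *phase* $a_j$ as $d_j:=J^{j-1}$ letters from $\mathbb Z_{\beta_j}$, where $\beta_j:=2^{b/d_j}$. Let $\mathcal T_j$ be the tree of all prefixes of addresses, letter by letter, up to the end of phase $j$. The tree $\mathcal T_0$ consists of the empty word.

The idea is to send one path down $\mathcal T_J$ while other paths occupy all its wrong turns. Those paths must be steered in the same way, but only through the earlier phases.

A *probe* $\pi$ of *type* $j$ consists of a copy of $\mathcal T_j$, with vertices $\pi[u]$, and a separate *sink*. The root of the copy is its *source*. Given a set $A$ of addresses, construct $\Gamma(A)$ as follows.

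1. Create a *main* probe $\pi^*$ of type $J$. Join its sink to $\pi^*[a]$ for all $a\in A$.
2. For $j=J,\dots,1$, for each probe $\pi$ of type at least $j$, each $1\le m\le d_j$, and each $\delta\in\mathbb Z_{\beta_j}\setminus\{0\}$, create a probe $\pi'$ of type $j-1$.
   - For each $w\in\mathbb Z_{\beta_j}^m$, add a *switch* $\pi'\langle w\rangle$ adjacent to the sink of $\pi'$.
   - For each such $w$ and each leaf $v$ of $\mathcal T_{j-1}$, join $\pi[vw]$ to both $\pi'[v]$ and $\pi'\langle w\rangle$.

The switch $\pi'\langle w\rangle$ is *open* for an address $a$ if $w$ consists of the first $m$ letters of $a_j$, with $\delta$ added to the last one. Otherwise it is *closed*. Its state depends only on $a_j$. Every probe other than $\pi^*$ has exactly one open switch.

**Lemma 5.** *Delete the switches that are closed for $a$. There are vertex-disjoint paths joining every source to its own sink if and only if $a\in A$. In any such system, the path of $\pi^*$ contains $\pi^*[a]$.*

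*Proof.* Suppose $a\in A$. Let each path follow the prefixes of $a$ to a leaf of its tree. The main path then goes to its sink. The path of any other probe $\pi'$ continues from its leaf $\pi'[v]$ through $\pi[vw]$ and its open switch $\pi'\langle w\rangle$. These vertices $\pi[vw]$ are distinct, and $vw$ is never a prefix of $a$. So the paths are disjoint.

Conversely, consider any such system. An open switch is the only neighbor of its sink, so it lies on the path of its own probe. We show by induction on $j$ that the path of every probe of type at least $j$ begins with its copies of the prefixes of $a_1\cdots a_j$. This is trivial for $j=0$.

For the step, let $v=a_1\cdots a_{j-1}$. By induction, every copy of a prefix of $v$ lies on the path of its own probe. Let $U$ be the set of all copies of proper extensions of $v$. Each neighbor of $U$ is a copy of $v$, a switch, or the main sink.

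Consider a probe $\pi'$ of type $j-1$. Outside $U$, the vertex $\pi'[v]$ is adjacent only to copies of prefixes of $v$ and to switches of other probes. So its path enters $U$. It can leave $U$ only through its open switch $\pi'\langle w\rangle$, whose only neighbor in $U$ is $\pi[vw]$. It therefore occupies that vertex.

It follows that, in every probe $\pi$ of type at least $j$, all siblings of the prefixes of $a$ in phase $j$ are occupied by other paths. Between $\pi[v]$ and the end of phase $j$, the path of $\pi$ cannot leave its tree either, since that would lead to a copy of a prefix of $v$ or to another probe's switch. So it follows $a_j$, which completes the induction.

The main path thus reaches $\pi^*[a]$. For the same reasons it can only continue to its sink, so $a\in A$. □

**Lemma 6.** *The graph $\Gamma(A)$ has $2^{\mathcal O(bJ)}$ vertices. Together, its sources, sinks and switches number at most $2^{6b}$. After deleting the sinks and switches, every path has fewer than $2^{9b}$ vertices.*

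*Proof.* Let $N_j$ be the number of probes of type at least $j$. Then $N_J=1$ and $N_{j-1}\le N_jd_j\beta_j$. The choice of $b$ ensures $d_j\le\beta_j$. Hence
$$\log N_j\le\sum_{i>j}\frac{2b}{J^{i-1}}\le\frac{4b}{J^j}.$$
There are thus at most $2^{4b}$ probes, each with at most $2^b$ switches. This gives the first two statements.

After the deletion, every edge joins a copy of a word to a copy of one of its proper extensions. Consider the graph on the copies of a word $u$ and of all its extensions. Removing the copies of $u$ separates it into the corresponding graphs for the children of $u$. If $u$ has $x$ copies, this cuts a path into at most $x+1$ pieces.

The empty word has $N_0$ copies, and a word ending in phase $j$ has $N_j$. Induction from the leaves gives
$$\lambda+1\le(N_0+1)\prod_{j=1}^J(N_j+1)^{d_j}.$$
The logarithm of the right side is at most $4b+1+\sum_j(4b/J+d_j)\le9b$. □

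This already shows that Theorem 2 is tight.

**Corollary 2.** *For infinitely many $k$, there is a graph as in Theorem 2 for which every valid set $Z$ has at least $k^{\varphi(k)/18}$ vertices.*

*Proof.* Take $b=J^{2J}$ and $k=2^{9b}$, so that $\varphi(k)\le2J$. Let $A$ contain all addresses, and let $B$ consist of the sources, sinks and switches of $\Gamma(A)$. For each $a$ there is a linkage joining the main source to its sink and every other source to its open switch. By Lemma 5, every linkage with these ends contains $\pi^*[a]$. Hence $|Z|\ge2^{bJ}=k^{J/9}$. □

### 5.2 From Clique to Path Packing

**Theorem 4.** *There is a polynomial-time many-one reduction from Clique to Path Packing with $k\le\kappa^6n^{\mathcal O(1/\varphi(n))}$.*

*Proof.* Assume that $n$ is large and $2\le\kappa\le n$. Let $J$ be the largest even integer with $J^{2J+1}\le2\log n$. Maximality gives $\varphi(n)\le2J+5$. Let $b$ be the least multiple of $J^{2J}$ with $bJ\ge2\log n$. Then $bJ\le4\log n$, so
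$$2^{bJ}\le n^4\qquad\text{and}\qquad2^b=n^{\mathcal O(1/\varphi(n))}.$$
Give the input vertices distinct names, each consisting of $J/2$ strings from $\{0,1\}^b$. Let $A$ be the set of concatenations of the names of two adjacent vertices.

We first construct a graph $G'$ with terminal pairs. Values are chosen by parallel routes, as in the classical reductions to disjoint paths [5].

1. For each of the $\kappa$ clique positions, introduce $J/2$ variables with values in $\{0,1\}^b$. For each variable, add a terminal pair joined by $2^b$ internally disjoint *routes*, one per value.
2. For each two clique positions, add a copy of $\Gamma(A)$. Its address is formed by the $J$ variables of these positions. The source and sink of each probe form a terminal pair.
3. For each switch $u$ and each value of the relevant variable that closes $u$, insert a new vertex into the route of that value. Add a *guard* pair of terminals, both adjacent exactly to this vertex and to $u$.

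We claim that all pairs can be joined by vertex-disjoint paths if and only if there is a $\kappa$-clique.

Suppose the paths exist. No path passes through a terminal of another pair. So each variable's path is one of its routes, which defines an assignment. The guards on the chosen routes must occupy all closed switches. The paths of the probes stay in their own gadgets, so by Lemma 5 every address lies in $A$. The assignment therefore names $\kappa$ pairwise adjacent vertices.

Conversely, a clique gives an assignment. Guards on the chosen routes use their switches, and all other guards use their route vertices. Lemma 5 routes the probes.

By Lemma 6, deleting $\kappa^22^{\mathcal O(b)}$ vertices from $G'$, including all terminals, leaves no path on $2^{9b}$ vertices. We can thus compute a number $M=\kappa^22^{\mathcal O(b)}$ that exceeds both $\lambda(G')$ and the number $q$ of terminal pairs.

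It remains to enforce the pairing by lengths. Number the terminals $1,\dots,2q$ so that $i$ is paired with $2q+1-i$. Attach to terminal $i$ a pendant path, its *tail*, with $iM$ new vertices. Ask for $q$ disjoint paths on $\ell=(2q+1)M$ vertices.

Disjoint paths between the pairs give such a packing, after adding the tails and shortening. Conversely, a path on $\ell$ vertices must meet two tails. It then contains their terminals $i$ and $i'$, and $i+i'\ge2q+1$. A packing of $q$ paths uses all $2q$ terminals, whose numbers sum to $q(2q+1)$. So equality holds for every path, and the paths join the prescribed pairs.

The construction has polynomial size, and $k=q\ell=\mathcal O(M^3)$. □

Theorems 3 and 4 fit together exactly.

**Theorem 5.** *The following are equivalent.*

1. *Linear Forest has a polynomial Turing kernel.*
2. *Path Packing has a polynomial Turing kernel.*
3. *Clique can be decided in polynomial time with queries of size $\kappa^{\mathcal O(1)}n^{\mathcal O(1/\varphi(n))}$.*

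*Under Hypothesis 1 all three are false.*

*Proof.* Statement (1) implies (2), and (2) implies (3) by Theorem 4. Assume (3), and use it to answer the Clique queries of Theorem 3. These have $\kappa=\mathcal O(k)$ and $n=k^{\mathcal O(\varphi(k))}$. Either $n\le k$ or $\varphi(n)\ge\varphi(k)$, and in both cases $n^{1/\varphi(n)}=k^{\mathcal O(1)}$. This gives (1). Finally, (3) contradicts Hypothesis 1 because $\varphi$ tends to infinity. □

Theorem 4 also gives evidence that no Turing kernel has a smaller order of exponent. For $\kappa\le\log n$ it produces $k=n^{\mathcal O(1/\varphi(n))}$, which yields the following.

**Corollary 3.** *If Path Packing has a Turing kernel of size $k^{o(\varphi(k))}$, then Clique with $\kappa\le\log n$ can be decided in polynomial time with queries of size $n^{o(1)}$.*

## 6 Finding and packing subgraphs from a hereditary class

Let $\mathcal F$ be a graph class closed under induced subgraphs. Given $G$ and $H\in\mathcal F$, the problem $\mathcal F$-Subgraph Test asks whether $H$ is a subgraph of $G$, with parameter $|V(H)|$. The problem $\mathcal F$-Packing asks for $q$ disjoint copies of $H$, with parameter $q|V(H)|$.

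Jansen and Marx call $\mathcal F$ *small/thin* if there is a constant $c$ such that each component of each member has at most $c$ vertices, or is bipartite with a side of size at most $c$. They also define the wider notion of a *splittable* class, which allows a bounded set of additional vertices with restricted attachments. We use it only through their theorem, which we state with the source of Long Path-hardness made explicit.

**Theorem 6** ([9])**.** *Let $\mathcal F$ be hereditary.*

1. *If $\mathcal F$ is small/thin, then $\mathcal F$-Packing has a polynomial kernel. Otherwise the problem is W[1]-hard or WK[1]-hard, or $\mathcal F$ contains all paths.*
2. *If $\mathcal F$ is splittable, then $\mathcal F$-Subgraph Test has a polynomial Turing kernel. Otherwise the problem is W[1]-hard or WK[1]-hard, or $\mathcal F$ contains all paths.*

**Theorem 7.** *Assume Hypothesis 1 and FPT $\ne$ W[1], and let $\mathcal F$ be hereditary. Then $\mathcal F$-Packing has a polynomial Turing kernel if and only if $\mathcal F$ is small/thin. Likewise, $\mathcal F$-Subgraph Test has one if and only if $\mathcal F$ is splittable.*

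*Proof.* A Turing kernel implies fixed-parameter tractability, which excludes the W[1]-hard cases of Theorem 6. Hypothesis 1 excludes the WK[1]-hard cases. If $\mathcal F$ contains all paths, then it contains all disjoint unions of paths. So Path Packing is a special case of both problems, with the same parameter, and Theorem 5 applies. □

## 7 Conclusion

The case of paths in the classification of Jansen and Marx lies just outside the range of polynomial Turing kernels. Keeping the best regions for pairs of boundary vertices yields queries of size $k^{\mathcal O(\log\log k/\log\log\log k)}$. This exponent is optimal for preserving linkages. Reducing it to a constant by any method is equivalent to a new kind of algorithm for Clique.

Two questions remain. First, does the WK[1] conjecture imply Hypothesis 1, or at least the failure of statement (3) in Theorem 5? Second, which hereditary classes containing all paths share the quasi-polynomial Turing kernels of linear forests? An answer would refine the two dichotomies into trichotomies.
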